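\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tZ}{\widetilde{Z}}

\begin{document}

\title{TOPOLOGICAL FACTORS AND SELF-JOININGS OF $\times2,\times3$ AND OTHER RANK TWO CARTAN ACTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nontrivial topological factor of the invertible $\times2,\times3$ system is a quotient by a finite affine group, with finitely many periodic points identified. This rests on a classification of the closed invariant subsets of $X\times X$ for rank two Cartan actions on tori and solenoids $X$. For tori this is the case left open by Lindenstrauss and Wang, who found non-homogeneous orbit closures in rank two. We prove that a closed invariant set is a finite union of homogeneous sets and of exceptional orbits of one explicit type. The proof combines effective equidistribution, positive entropy measure rigidity and linear forms in logarithms.
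\end{abstract}

\maketitle

\section{Introduction}

\subsection{Closed invariant sets and factors in rank two}
Let $K$ be a number field and let $S=\{1,2,3\}$ be a set of three places of $K$ containing the archimedean ones. We assume that each of the completions $F_1,F_2,F_3$ is $\R$, $\mathbb C$ or some $\Q_p$. Embed $K$ diagonally in $F=F_1\times F_2\times F_3$, and write $\cO_S$ for the ring of $S$-integers. A \emph{lattice} in $K$ is a subgroup commensurable with $\cO_S$. Let $A\cong\Z^2$ be a subgroup of finite index in $\cO_S^\times$, and assume that no finite index subgroup of $A$ lies in a proper subfield of $K$. For an $A$-invariant lattice $\mathfrak a$, the group $A$ acts by automorphisms on the compact connected group
$$X=F/\mathfrak a .$$
We call this a \emph{rank two Cartan action}. When all three places are archimedean we obtain exactly the faithful, totally irreducible Cartan $\Z^2$-actions on tori. When $K=\Q$ we obtain the invertible extension of multiplication by two distinct primes $p$ and $q$ on the circle, with
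$$X=(\R\times\Q_p\times\Q_q)/\Z[1/pq].$$

By theorems of Furstenberg \cite{F} and Berend \cite{B1,B2}, a proper closed invariant subset of $X$ is finite. The next question is to describe the closed invariant subsets of
$$Y=X\times X=F^2/\Lambda,\qquad \Lambda=\mathfrak a^2,$$
under the diagonal action. These are the topological self-joinings, and they govern the topological factors of $X$. For Cartan actions of rank at least three on tori, Lindenstrauss and Wang \cite{LW} proved that all orbit closures in the square are homogeneous. In rank two they constructed a counterexample, and they left the classification open.

We write a point of $F^2$ as $z=(z_1,z_2,z_3)$ with $z_i\in F_i^2$.

\begin{definition}
For an affine line $H=\{\lambda=\omega\}$ in $K^2$, put $H_F=\{z\in F^2:\lambda(z)=\omega\}$. The image of $H_F$ in $Y$ is called a \emph{rational line}. If $P_1,P_2,P_3\in K^2$ are not collinear, the image in $Y$ of $(P_1,P_2,P_3)\in F^2$ is called a \emph{triangle point}. Its \emph{sides} are the three rational lines defined by the pairs of points $P_i$.
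\end{definition}

A rational line is a torsion translate of a connected invariant subgroup, so it has finitely many images under $A$. A triangle point lies on no rational line. On the other hand, $(P_1,P_2,P_3)$ differs only in the $i$-th component from a point of the side opposite to $P_i$, and every large element of $A$ strongly contracts some $F_i$. So the orbit of a triangle point accumulates only on the images of its sides. Orbits which accumulate on three rational lines in this way are due to Lindenstrauss and Wang. We show that there are no other exceptions.

\begin{theorem}\label{main}
For a rank two Cartan action, let $Z\neq Y$ be a closed $A$-invariant subset of $Y$. Then $Z$ is the union of finitely many rational lines, finitely many torsion points, and finitely many orbits of triangle points whose sides lie in $Z$.
\end{theorem}

This determines the topological factors.

\begin{theorem}\label{factors}
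Consider a rank two Cartan action for which $\pm1$ are the only roots of unity in $K$, for example $\times2,\times3$. Let $\pi:X\to X'$ be a continuous equivariant surjection onto a Hausdorff $A$-space with more than one point. Then there are a finite group $G$ of maps $x\mapsto\pm x+x_0$, normalized by $A$, and a finite set $\Phi$ of torsion points such that
$$\pi^{-1}(\pi(x))=Gx\qquad\text{for every }x\in X\setminus\Phi .$$
\end{theorem}

\subsection{Related results}
For invariant measures of positive entropy the corresponding questions have been answered. Extending Rudolph's theorem \cite{R}, Einsiedler and Lindenstrauss \cite{EL} described such measures for higher rank actions on tori and solenoids. They deduced that measurable factors of Haar measure are algebraic; see also Katok, Katok and Schmidt \cite{KKS}. Theorem \ref{factors} is the topological counterpart. It does not follow formally, since a topological factor could make identifications on a null set. The gap between the topological theories of irreducible and reducible actions is pointed out in \cite[\S1.1]{EL}.

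Meiri and Peres \cite{MP} proved that closed subsets of $\T^d$ invariant under two coprime integers have integer Hausdorff dimension. Yu \cite{HY} studied orbits in $\T^2$ under three multipliers. Maucourant \cite{Mc} constructed non-homogeneous orbit closures for other reducible higher rank actions. Shapira and Wang \cite{SW} applied the theorem of \cite{LW} to Euclidean minima of CM fields. Our argument uses that there are exactly three places and two copies of $X$. We make no claim about higher powers of $X$.

\subsection{Orbits near rational lines}
Identify $A$ with a lattice in a plane. The times at which an orbit is close to a rational line form a union of homothetic triangles. Along an edge of such a triangle the orbit keeps a fixed distance from the line. In rank two an edge carries only a rank one action, which has no rigidity by itself. This is the main difficulty.

The central step of this paper shows that in a proper closed invariant set, every long edge is almost entirely covered by at most two triangles belonging to other lines (Proposition \ref{two}). We first use equidistribution and entropy to bound the number of covering triangles from above. We then use linear forms in logarithms to show that three covering triangles would force too many more.

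Several ingredients have precedents. Obtaining exponential equidistribution of a Lyapunov direction from a Liouville inequality goes back to Katznelson \cite{K} for tori. Spatzier and Yang \cite{SY} do this for both real and $p$-adic directions on solenoids. The use of positive entropy to prove topological statements appears in \cite{BLMV}. Our count of excursions near rational lines is analogous to the count of cusp excursions in \cite{EK}. Applying linear forms in logarithms to a long gap in an expansion is the method of Stewart \cite{St}.

We record two more consequences of Theorem \ref{main}. Neither has an entropy assumption.

\begin{corollary}\label{chain}
Every descending chain of closed invariant subsets of $Y$ stabilizes. The support of an invariant probability measure on $Y$ is either $Y$ or a finite union of rational lines and torsion points.
\end{corollary}

A \emph{rational circle} in $\T^2$ is a rational translate of a one-dimensional subtorus.

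\begin{corollary}\label{torus}
Let $p\neq q$ be primes, and let $W\neq\T^2$ be a closed set with $pW=qW=W$. Then $W$ is the union of finitely many rational circles and a set of rational points which accumulates only on these circles. If $W$ is the support of a $\times p,\times q$-invariant probability measure, this set of rational points can be taken finite.
\end{corollary}

\subsection{Organization of the paper}
In \S\ref{prelim} we state the theorems that we use and set up the geometry of triangles. In \S\ref{equi} we show that the uncovered part of a long edge has density zero. In \S\ref{entropy} we make this quantitative. Theorem \ref{main} is proved in \S\ref{junctions}, and its consequences in \S\ref{applications}.

\begin{notation}
We normalize $|\cdot|_i$ as the module of $F_i$, so that at a complex place it is the square of the usual absolute value. Thus $|x+y|_i\le4\max(|x|_i,|y|_i)$. Products carry the maximum norm, and a ball of radius $r$ in $F$ has Haar measure comparable to $r^3$. Put
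$$\Pi=\{\xi\in\R^3:\xi_1+\xi_2+\xi_3=0\},\qquad \chi(a)=(\log|a|_1,\log|a|_2,\log|a|_3).$$
The map $\chi$ embeds $A$ as a cocompact discrete subgroup of $\Pi$. We fix $r_0\ge1$ such that every point of $\Pi$ is within $r_0$ of $\chi(A)$. The letter $C$ and the constants implied by $\ll$ and $O(\cdot)$ may depend on the action and on $Z$, but never on the point of $Z$ under consideration.
\end{notation}

\section{Preliminaries on solenoids and rational lines}\label{prelim}

\subsection{Three known theorems}
The characters of $F/\mathfrak c$, for a lattice $\mathfrak c$, are indexed by a lattice in $K$. A nonzero element of $K$ is nonzero in each $F_i$, so each $F_i$ has dense image in $F/\mathfrak c$. By duality, a closed connected subgroup of $Y$ invariant under a finite index subgroup of $A$ is $0$, $Y$, or a rational line through $0$. Our actions are totally irreducible, contain hyperbolic elements and have no virtually cyclic factors. Hence the first two theorems below apply to them.

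\begin{theorem}[Berend \cite{B1,B2}]\label{berend}
Let $\mathfrak c$ be an $A$-invariant lattice. A proper closed subset of $F/\mathfrak c$ invariant under a finite index subgroup of $A$ is a finite set of torsion points.
\end{theorem}

\begin{theorem}[Einsiedler and Lindenstrauss {\cite[Theorem 1.3]{EL}}]\label{el}
An ergodic $A$-invariant probability measure on $Y$ is the average of finitely many measures $\mu_j$, permuted by $A$ and ergodic under a finite index subgroup $A'$, with the following property. Each $\mu_j$ is invariant under translation by a closed $A'$-invariant subgroup $G_j$, and its image in $Y/G_j$ has zero entropy for every element of $A'$.
\end{theorem}

The third theorem is a special case of the standard lower bounds for complex and $p$-adic linear forms in logarithms. Here $\operatorname{ht}$ is the logarithmic Weil height.

\begin{theorem}[Matveev \cite{Mt}, Yu \cite{Y}]\label{baker}
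There is $B_0=B_0(K,S,A)$ such that for all $w\in S$, $\beta\in K^\times$ and $a\in A$ with $\beta a\neq1$,
$$\log|\beta a-1|_w\ge-B_0\,(1+\operatorname{ht}\beta)\log(2+\|\chi(a)\|).$$
\end{theorem}

\subsection{Reduction to finitely many lines}
A nonzero $K$-linear form $\lambda$ on $K^2$ induces an open equivariant map $\lambda:Y\to X_\lambda=F/\lambda(\Lambda)$. Its fibers are the images of the sets $\{\lambda=x\}$, $x\in F$. The fibers over torsion points are the rational lines in the direction $\ker\lambda$.

\begin{lemma}\label{lines}
Let $Z\neq Y$ be closed and invariant, and let $L$ be the union of the rational lines contained in $Z$.
\begin{enumerate}
\item Every fiber of a map $\lambda:Y\to X_\lambda$ which lies in $Z$ is a rational line. Only finitely many rational lines lie in $Z$.
\item An ergodic invariant measure on $Z$ which has positive entropy for some element of $A$ is supported on $L$.
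\item If $L=\emptyset$, then $Z$ is a finite set of torsion points.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The points of $X_\lambda$ whose fibers lie in $Z$ form a proper closed invariant set. By Theorem \ref{berend} it is a finite set of torsion points. It remains to bound the number of directions. A nontrivial character of $Y$ integrates to zero over the rational lines of all directions but one. So lines with distinct directions equidistribute, and infinitely many directions would give $Z=Y$.

(2) The groups $G_j$ of Theorem \ref{el} are infinite. By Theorem \ref{berend}, each projects onto one of the two factors $X$, so its identity component is nontrivial. This component is not $Y$, hence it is a rational line. The support of $\mu_j$ is a union of its cosets, and we apply (1).

(3) If $Z$ projected onto a factor $X$, the Haar measure of $X$ would lift to an ergodic invariant measure on $Z$, contradicting (2). So both projections are finite sets of torsion points.
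\end{proof}

\subsection{Standing assumption}
Until the end of \S\ref{junctions}, $Z\ne Y$ is closed and invariant and $L\neq\emptyset$. Let $\tZ\subset F^2$ be the preimage of $Z$. Let $\cL$ be the set of affine lines $H\subset K^2$ with $H_F\subset\tZ$, and let $\cP$ be the set of intersection points of non-parallel members of $\cL$. Both sets are invariant under $A$ and $\Lambda$, and finite modulo $\Lambda$.

Fix one linear form for each direction occurring in $\cL$. Write $H=\{\lambda_H=\omega_H\}$ with $\lambda_H$ among these forms, and put
$$d_H(z)=\lambda_H(z)-\omega_H\in F .$$
Fix a fractional $\cO_S$-ideal $\mathfrak b$ which contains all $\omega_H$, all $\lambda_H(P)$ with $P\in\cP$, and the coordinates of all $P\in\cP$. By the product formula,
\begin{equation}\label{product}
|\gamma|_1|\gamma|_2|\gamma|_3\gg1\qquad(0\neq\gamma\in\mathfrak b).
\end{equation}

\subsection{Triangles, edges and traces}
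Let $z\in\tZ$. For $H\in\cL$ and $P\in\cP$ put
$$t_i(H)=-\log|d_H(z)|_i-\kappa,\qquad t_i(P)=-\log\|z_i-P\|_i-\kappa .$$
These take values in $\R\cup\{\infty\}$. The constant $\kappa$ is chosen below. For a line or point $O$, the \emph{depth} of $\xi\in\Pi$ is
$$D_O(\xi)=\min_i\,(t_i(O)-\xi_i).$$
The set $\{D_O\ge0\}$ is a triangle, possibly empty or unbounded. Depth is unchanged when $(z,O,\xi)$ is replaced by $(az+v,aO+v,\xi-\chi(a))$ with $a\in A$, $v\in\Lambda$.

Since there are finitely many directions, there is $c\ge1$, independent of $\kappa$, such that
\begin{equation}\label{meet}
t_i(P)-c\le\min\bigl(t_i(H),t_i(H')\bigr)\le t_i(P)+c\qquad\text{if }H\cap H'=\{P\}.
\end{equation}
If $O,O'$ are distinct points or distinct parallel lines, then \eqref{product} gives $\sum_i\min(t_i(O),t_i(O'))\le C-3\kappa$. We fix $\kappa$ so large that for such pairs
\begin{equation}\label{disjoint}
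\sum_i\min\bigl(t_i(O),t_i(O')\bigr)\le-30c,\qquad\text{and hence}\qquad\min(D_O,D_{O'})\le-10c\ \text{ on }\Pi .
\end{equation}

Put $\rho_z(\xi)=\sup_{H\in\cL}D_H(\xi)$. This is either identically infinite or $1$-Lipschitz in $\xi$. The map $z\mapsto\rho_z(0)$ descends to a continuous function $Z\to\R\cup\{\infty\}$ which is infinite exactly on $L$. So
$$Z_h=\{z\in Z:\rho_z(0)\le h\}$$
is a compact subset of $Z\setminus L$. We put $h_0=3c+r_0$.

\begin{definition}
If $t_w(H)<\infty$, the \emph{$w$-edge} of $H$ is
$$E=\{\xi\in\Pi:\ \xi_w=t_w(H),\ \ \xi_j\le t_j(H)\text{ for }j\neq w\}.$$
When nonempty it has length $\sum_it_i(H)\le\infty$. The \emph{trace} of $H'\in\cL$ on $E$ is the interval $\{\xi\in E:D_{H'}(\xi)>3c\}$, provided this is nonempty. Its \emph{overshoot} is $t_w(H')-t_w(H)$, which exceeds $3c$. A point of $E$ lying in no trace is \emph{exposed}.
\end{definition}

If $H'$ has a trace on $E$, then $H'\neq H$, and $H'$ is not parallel to $H$ by \eqref{disjoint}. We call $P=H\cap H'$ the \emph{point of the trace}. By \eqref{meet},
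\begin{equation}\label{tracepoint}
D_P\ge-c\ \text{ on the trace},\qquad |t_w(P)-t_w(H)|\le c .
\end{equation}
Traces of distinct lines $H',H''$ on $E$ have distinct points. Indeed, a common point $P$ would be $H'\cap H''$, and \eqref{meet} would give $t_w(P)>t_w(H)+2c$. By \eqref{disjoint} it follows that the traces on $E$ are pairwise disjoint.

Let $b(r)$ be the least integer such that, for every $z\in\tZ$ and every segment of length $r$ in an edge, the exposed points of the segment can be covered by $b(r)$ unit intervals.

\subsection{Outline of the proof}
We first prove $b(r)=o(r)$. It follows that orbits carry no entropy along edges. Together with Theorem \ref{el}, this shows that $Z_{h_0}$ has dimension zero, and then Theorem \ref{baker} gives $b(r)\le r^{o(1)}$. Running the count once more, we find that a segment of length $r$ meets at most $\exp((\log r)^{o(1)})$ long traces.

In the other direction, Theorem \ref{baker} shows that all but one of the gaps between long traces are wide. Each wide gap contains another trace. So three long traces would generate a Cantor set of traces, violating the upper bound. Hence there are at most two. Finally, two adjacent long traces force $z$ to be a triangle point.

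\section{Equidistribution and the density of exposed points}\label{equi}

\subsection{Preparation for the proof}
For each $w$, fix a basis $u_w,v_w$ of $A$ in the open cone where $\chi_w>0$ and $\chi_j<0$ for both $j\ne w$. Fix $C_0\ge h_0+1$ larger than all $\|\chi(u_w)\|$ and $\|\chi(v_w)\|$. For $T\ge0$ let $\Omega_w(T)\subset Z$ be the image of the set of $z\in\tZ$ for which there are $H\in\cL$ and a labeling $S=\{w,j,k\}$ with
\begin{equation}\label{omega}
t_w(H)\ge T,\qquad|t_j(H)|\le C_0,\qquad t_k(H)\ge-C_0 .
\end{equation}
The $j$-edge of $H$ then contains the segment $2C_0\le\xi_w\le T$. For integers $l\ge0$, choose $a_l=a_l^{w,j}\in A$, with $a_0=1$, such that $\chi(a_l)$ is within $r_0$ of the point $(\xi_w,\xi_j,\xi_k)=(l,0,-l)$. These times follow the edge at bounded distance.

For one of our forms $\lambda$, let $\Omega^\lambda_w(T)$ be defined by the additional condition $\lambda_H\neq\lambda$. Fix a compact set $\cB\subset F^2$ which maps onto $Y$.

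\begin{lemma}\label{porous}
There is $\eta>0$ such that $\lambda(\Omega_w^\lambda(T))\subset X_\lambda$ can be covered by $O(e^{(3-\eta)T})$ balls of radius $e^{-T}$.
\end{lemma}

\begin{proof}
For $z\in\cB$ only finitely many $H$ can satisfy \eqref{omega}, so we fix $H$ and $j$. The $j$-components of the elements $a_ld_H(z)=d_{a_lH}(a_lz)$ lie in a fixed compact set $U\subset F_j^\times$. The other two components are $O(e^{-l})$ and $O(e^{l-T})$.

Let $H'\in\cL$ be parallel to $H$. Then $(d_{H'},\lambda)$ are affine coordinates on $F^2$. An element $t\in U\subset F$ does not belong to $K$, so $\{d_{H'}=t\}\not\subset\tZ$ by Lemma \ref{lines}(1). Put $\mathfrak c=\lambda(\Lambda\cap\ker\lambda_H)$. Since $U$ is compact and $\cL/\Lambda$ is finite, there is $\epsilon>0$ with the following property. For all such $H'$ and $t$ there is $y\in F$ such that no $z'\in\tZ$ satisfies
$$d_{H'}(z')\in B(t,\epsilon),\qquad\lambda(z')\in B(y,\epsilon)+\mathfrak c .$$

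Cut $\cB$ into finitely many pieces, so small that for every $l$ the $j$- and $k$-components of $a_l\lambda(z)$ and $a_ld_H(z)$ vary by less than $\epsilon/100$ on each piece. This is possible because $\chi_j(a_l),\chi_k(a_l)\le r_0$. Let $V\subset F_w$ be the set of $w$-components of $\lambda(z)$, for $z\in\tZ$ in one piece satisfying \eqref{omega}. Since $F_w$ is dense in $F/\mathfrak c$, there is $R$ such that every translate of the $R$-ball of $F_w$ is $\epsilon/100$-dense in $F/\mathfrak c$. Apply the property above to $H'=a_lH$ and $z'=a_lz$. For $C\le l\le T-C$, it shows that every $R$-ball in $F_w$ contains the center of a ball of radius $\epsilon/100$ disjoint from $a_lV$.

Thus $V$ is porous, with a fixed constant, at all scales between $e^{-T+C}$ and $e^{-C}$. Subdivide $F_w$ repeatedly into cubes (or $p$-adic balls), with a sufficiently large fixed ratio. At each of these scales $V$ misses at least one child of every cube. So $V$ is covered by $O(e^{(1-\eta)T})$ balls of radius $e^{-T}$. The other two coordinates contribute a factor $O(e^{2T})$.
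\end{proof}

Let $\overline A_w$ be the closure of $A$ in $F_w^\times$. We regard $F_w$ as a subset of $F$.

\begin{lemma}\label{effective}
Let $m$ be a measure on a coset of $\overline A_w$ with a smooth, compactly supported density. If $a\in A$ and $0\le T\le\chi_w(a)/14$, then for every ball $V\subset X_\lambda$ of radius $e^{-T}$,
$$m\{t:at\in V\}\ll_m e^{-3T}.$$
Moreover, the Fourier transform of $m$ on $F_w$ tends to zero at infinity.
\end{lemma}

\begin{proof}
Since $A$ has rank two, $\overline A_w$ is not discrete. If $F_w$ is $\R$ or $\Q_p$, it is therefore open. If $F_w=\mathbb C$, it is open, or its identity component is a circle or a logarithmic spiral. The positive real ray is excluded, because otherwise a finite index subgroup of $A$ would lie in the proper subfield $K\cap\R$. Circles and spirals have nonzero curvature. So in all cases $|\widehat m(x)|\ll_m|x|_w^{-1/4}$.

Majorize a ball of radius $e^{-T}$ in $F$ by a nonnegative function whose Fourier transform is $O(e^{-3T})$ and is supported in the ball of radius $e^T$. Periodize this function and expand it in characters of $X_\lambda$. There are $O(e^{3T})$ frequencies $k$. By the product formula each $k\neq0$ satisfies $|k|_w\gg e^{-2T}$. The measure in question is therefore
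$$\ll_m e^{-3T}\bigl(1+e^{3T}e^{-(\chi_w(a)-2T)/4}\bigr)\ll e^{-3T}.\qedhere$$
\end{proof}

\subsection{Exposed points have density zero}

\begin{proposition}\label{null}
The closed subset
$$\cN_w=\{t\in F_w^\times:\ d_H(z)=t\text{ and }\rho_z(0)\le h_0\text{ for some }z\in\tZ,\ H\in\cL\}$$
of $F_w^\times$ has Haar measure zero in every coset of $\overline A_w$.
\end{proposition}

\begin{proof}
Closedness follows from the compactness of $Z_{h_0}$. Suppose that the measure is positive in some coset. Then there are a line $H$, a probability measure $\nu\le m$ with $m$ as in Lemma \ref{effective}, and a Borel family $z_t\in\tZ$ such that $d_H(z_t)=t$ and $\rho_{z_t}(0)\le h_0$ for $\nu$-almost every $t$. Put $\lambda=\lambda_H$.

Let $\xi^N\in\Pi$ have $w$-coordinate $2N$ and other coordinates $-N$. Average the law of $az_t\in Y$ over all $a$ with $\|\chi(a)-\xi^N\|\le N/2$, and let $\mu$ be a weak limit as $N\to\infty$. Then $\mu$ is $A$-invariant. The Fourier transform of $\nu$ tends to zero at infinity, since $\nu\le m$. Hence $\lambda_*\mu$ is Haar measure. The same holds for almost every ergodic component of $\mu$, so these have positive entropy. By Lemma \ref{lines}(2), $\mu$ is carried by the rational lines in $Z$ which are not parallel to $H$.

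Let $D_0$ be large. We obtain arbitrarily large $N$, and $a$ as above, such that with $\nu$-probability at least $1/2$ the point $z_t$ has a line $H'\in\cL$, not parallel to $H$, with $D_{H'}(\chi(a))\ge D_0$. This depth is at most $h_0+3N/2$, because $D_{H'}(0)\le h_0$. Hence there are an integer $D$ with $D_0-1\le D\le h_0+3N/2$ and an index $j$ such that, with probability at least $1/(6D^2)$, some such $H'$ satisfies
$$D\le D_{H'}(\chi(a))=t_j(H')-\chi_j(a)<D+1 .$$
Choose $a'\in A$ with $\chi(a'/a)$ within $r_0$ of the vector whose $j$-coordinate is $D$ and whose other coordinates are $-D/2$. Fix $w'\neq j$. For all $t$ in this event, $a'z_t\in\Omega^\lambda_{w'}(D)$. Also $\chi_w(a')\ge3N/2-D/2-r_0\ge D/3$ if $N$ is large.

Put $T=D/42$. We have $\lambda(a'z_t)=a'\omega_H+a't$ and $\Omega^\lambda_{w'}(D)\subset\Omega^\lambda_{w'}(T)$. Lemmas \ref{porous} and \ref{effective} now give $D^{-2}\ll_m e^{-\eta D/42}$. This is false if $D_0$ is large.
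\end{proof}

\begin{corollary}\label{density}
$b(r)=o(r)$.
\end{corollary}

\begin{proof}
Let $J$ be a segment of length $r$ in the $w$-edge of $H$, and let $\tau$ be the $w$-component of $d_H(z)$. Let $\xi\in J$ be exposed and at distance at least $s$ from the ends of $J$. Take $a$ with $\|\chi(a)-\xi\|\le r_0$. Then $az$ represents a point of $Z_{h_0}$. The $w$-component $a\tau$ of $d_{aH}(az)$ lies in a fixed compact set $U\subset F_w^\times$, and the other components are $O(e^{-s})$. By compactness, the distance from $a\tau$ to $\cN_w\cap U$ tends to zero uniformly as $s\to\infty$. (If $\cN_w\cap U$ is empty, there is no such $\xi$ for large $s$.)

Write $a=u_w^kv_w^l$. As $\xi$ varies in $J$, the integer $k$ stays in an interval of length $O(r)$, and each $k$ accounts for $O(1)$ unit intervals of $J$. Consider the rotation by $u_w$ of the compact group $F_w^\times/v_w^{\Z}$. By Proposition \ref{null}, the image of $\cN_w\cap U$ is a compact set which is null for every invariant measure of this rotation. So for each $\epsilon>0$ it has a neighborhood which every sufficiently long orbit segment visits with frequency less than $\epsilon$. Choosing $s$ accordingly, we get $b(r)\ll\epsilon r+s$ for large $r$.
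\end{proof}

\section{Entropy along edges}\label{entropy}

\subsection{Covering numbers}
For $\Omega\subset Y$, let $N_w(\Omega,T)$ be the least number of balls of radius $e^{-T}$ in $F_w^2$ which cover the $w$-components of all points of $\cB$ lying over $\Omega$.

\begin{lemma}\label{concat}
Let $g_0=1,g_1,\dots,g_m\in A$ and $T_0,\dots,T_{m-1}\ge0$ satisfy
$$|\chi_w(g_{i+1}/g_i)-T_i|\le2r_0,\qquad\chi_j(g_{i+1}/g_i)\le2r_0\quad(j\neq w).$$
If $g_i\Omega\subset\Omega_i$ for $0\le i<m$, then $N_w(\Omega,\chi_w(g_m))\le C^{m+1}\prod_iN_w(\Omega_i,T_i)$.
\end{lemma}

\begin{proof}
For $z^0\in\cB$ over $\Omega$, choose $z^i\in\cB$ over $g_iz^0$. Write $(g_{i+1}/g_i)z^i=z^{i+1}+y_i$ with $y_i\in\Lambda$. If $z^i_w$ lies in a given ball of radius $e^{-T_i}$, then $y_i$ lies in a set of bounded diameter. So $y_i$ takes at most $CN_w(\Omega_i,T_i)$ values. The sequence $(y_i)$ determines $g_mz^0$ up to a bounded error, and hence $z^0_w$ up to $O(e^{-\chi_w(g_m)})$.
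\end{proof}

\begin{lemma}\label{edgecount}
For integers $T\ge1$,
$$N_w(\Omega_w(T),T)\le\sum_{m\le C(b(T)+1)}\binom{T}{m}C^{m+1}.$$
In particular $N_w(\Omega_w(T),T)\le e^{o(T)}$.
\end{lemma}

\begin{proof}
Let $z$ and $H$ satisfy \eqref{omega}, and parametrize the $j$-edge of $H$ by $\xi_w$. We can cut $[0,T]$ at $O(b(T)+1)$ integers so that each piece $[l,l']$ either has length one or lies in a single trace.

In the second case, let $P$ be the point of the trace. By \eqref{tracepoint}, $a_lz$ is at bounded distance from $a_lP$, and their $w$-components are at distance $O(e^{-(l'-l)})$. Only finitely many points of $\cP$ are at bounded distance from $\cB$. So $a_lz$ lies over a subset $\Omega\subset Y$, depending only on $l'-l$, with $N_w(\Omega,l'-l)\ll1$. In the first case this holds with $\Omega=Y$. Apply Lemma \ref{concat} and sum over the choices of $j$ and of the cuts. The last assertion follows from Corollary \ref{density}.
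\end{proof}

\subsection{Dimension zero away from the lines}

\begin{proposition}\label{zero}
$N_w(Z_{h_0},T)\le e^{o(T)}$.
\end{proposition}

\begin{proof}
Write $u=u_w$, $v=v_w$ and $\theta=\chi_w(u)$. Suppose the claim is false. Then for some $\alpha>0$ and infinitely many $n$ there is a set $E_n\subset\cB$ of at least $e^{\alpha n}$ points over $Z_{h_0}$ whose $w$-components are $e^{-\theta n}$-separated.

Fix a small $\epsilon>0$. Let $\mu$ be a weak limit of the uniform measures on the points
$$v^mu^kz\in Y,\qquad z\in E_n,\quad0\le m<\epsilon n,\quad0<k\le n .$$
It is $A$-invariant. By Lemma \ref{edgecount}, choose $l_0\ge1/\epsilon$ such that $N_w(\Omega_w(T),T)\le e^{\epsilon T}$ whenever $T\ge l_0\min(\chi_w(u),\chi_w(v))$. Put $h=(l_0+1)C_0$.

By Lemma \ref{lines}(2), the restriction of $\mu$ to $Z\setminus L$ has zero entropy for $u$. So for large $l_1\ge1/\epsilon$, all but less than $\epsilon$ of its mass is covered by $e^{\epsilon l_1/2}$ open Bowen balls of length $l_1$ and small fixed radius. A lift of such a ball has diameter $O(e^{-\theta l_1})$ in the $w$-component. Let $G$ be the image of the union of these balls under $u^{l_1}$. Then $G$ is open, and for large $l_1$,
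$$\mu(Z_h\setminus G)<\epsilon,\qquad N_w(u^{-l_1}G,\theta l_1)\le e^{\epsilon l_1}.$$
The set $Z_h\setminus G$ is closed. So for arbitrarily large $n$ there is $m<\epsilon n$ such that at least half of the points $z\in E_n$ have $v^mu^kz\in Z_h\setminus G$ for at most $4\epsilon n$ values $k\in(0,n]$.

Let $g_0,\dots,g_{m+n}$ be the path $1,v,\dots,v^m,v^mu,\dots,v^mu^n$. For each such $z$ we cut this path into pieces, working backwards from $i=m+n$. From an index $i>0$ we pass to an index $i'<i$ as follows.

\emph{Case 1: $\rho_z(\chi(g_i))>h$.} Choose $H$ with $D_H(\chi(g_i))>h$. The function
$$f(l)=\min_{j\ne w}\bigl(t_j(H)-\chi_j(g_l)\bigr)$$
increases in steps of at most $C_0$. Since $t_w(H)>h_0\ge D_H(0)$, we have $f(0)\le h_0$. Let $i'$ be the last index with $f(i')\le C_0$. Then $f(i')>0$ and $i-i'\ge l_0$. Moreover $g_{i'}z$ lies over $\Omega_w(\chi_w(g_i/g_{i'}))$.

\emph{Case 2: Case 1 fails, $g_iz$ lies over $G$, and $i-l_1\ge m$.} Put $i'=i-l_1$. Then $g_{i'}z$ lies over $u^{-l_1}G$.

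\emph{Case 3: otherwise.} Put $i'=i-1$.

Cases 1 and 2 produce at most $2\epsilon n$ pieces. Case 3 produces at most $4\epsilon n+m+l_1$. So for large $n$ there are at most $8\epsilon n$ pieces, and there are at most $\exp(O(\epsilon\log(1/\epsilon))n)$ ways to choose the pieces and their cases. For each choice, Lemma \ref{concat} covers the $w$-components of the corresponding points by $e^{O(\epsilon n)}$ balls of radius $e^{-\theta n}$. The implied constants do not depend on $\epsilon$. Each ball contains $O(1)$ of these $w$-components. Thus $\alpha\ll\epsilon\log(1/\epsilon)$, which is false for small $\epsilon$.
\end{proof}

\subsection{Counting traces}

\begin{lemma}\label{visits}
There is $B_1$ with the following property. Let $J$ be a segment of length $r\ge2$ in a $w$-edge for $z$, and let $\Omega\subset Y$. The number of $a\in A$ such that $\chi(a)$ is within $r_0$ of $J$ and $az$ lies over $\Omega$ is $O(N_w(\Omega,B_1\log r))$.
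\end{lemma}

\begin{proof}
Let the edge belong to $H$, and let $\tau$ be the $w$-component of $d_H(z)$. For the elements $a$ in question, $|a\tau|_w$ is bounded above and below. By Theorem \ref{baker} with $\beta=1$, distinct $a,a'$ satisfy $|a\tau-a'\tau|_w\gg r^{-B_0}$.

Choose $y\in\Lambda$ with $az+y\in\cB$. The line $aH+y$ passes at bounded distance from $\cB$, so it belongs to a fixed finite set. Since $a\tau$ is the $w$-component of $d_{aH+y}(az+y)$, a ball of radius $r^{-B_0}$ contains the $w$-component of $az+y$ for only $O(1)$ elements $a$. So $B_1=B_0$ works.
\end{proof}

Taking $\Omega=Z_{h_0}$ and using Proposition \ref{zero}, we obtain
\begin{equation}\label{subpoly}
b(r)\le r^{o(1)}.
\end{equation}

\begin{lemma}\label{overshoot}
Suppose that, for all $z\in\tZ$, every segment of length $r$ in an edge contains a closed segment of length $\ell$ lying in a trace. Then every trace containing a closed segment of length $r$ has overshoot greater than $\ell$.
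\end{lemma}

\begin{proof}
We may assume that $J$ is a closed segment of length $r$ in the trace of $H'$ on the $1$-edge of $H$. Let $P$ be the point of this trace, and suppose that its overshoot $o$ is at most $\ell$. The segment $J+(o,-o,0)$ lies in the $1$-edge of $H'$. It therefore contains points $\xi'$ and $\xi'+(0,o,-o)$ which lie in one trace. Let $P'$ be the point of that trace. By \eqref{tracepoint}, $t_1(P')-t_1(P)\ge o-2c>0$, so $P'\neq P$.

The point $\xi=\xi'+(-o,o,0)$ lies in $J$, so $D_P(\xi)\ge-c$. Each coordinate of $\xi$ is at most the same coordinate of $\xi'$ or of $\xi'+(0,o,-o)$. So $D_{P'}(\xi)\ge-c$ as well. This contradicts \eqref{disjoint}.
\end{proof}

Put $M(r)=\exp((\log r)^{1/4})$.

\begin{proposition}\label{sparse}
The following hold for all sufficiently large $r$, all $z\in\tZ$, and every segment $J$ of length $r$ in an edge.
\begin{enumerate}
\item At most $M(r)$ traces meet $J$ in length at least $r^{1/2}$. They cover $J$ up to a set of measure at most $r^{2/3}$.
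\item Some trace meets $J$ in length at least $r/M(r)$.
\item Every trace of length at least $r$ has overshoot at least $r/M(r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Remove from $J$ at most $b(r)$ unit intervals covering its exposed points. Each of the at most $b(r)+1$ remaining intervals lies in one trace. By \eqref{subpoly}, the removed intervals and the remaining intervals shorter than $r^{1/2}$ have total length at most $r^{2/3}$. This proves the second sentence of (1). By Lemma \ref{overshoot}, it also shows that a trace of length at least $r^{1/2}$ has overshoot at least $r^{1/5}$.

Let $J$ lie in a $w$-edge, and let the trace of $H'$ meet $J$ in length at least $r^{1/2}$. Unless this trace contains the interior of $J$, it has an endpoint $\xi$ in the interior of $J$. There $D_{H'}(\xi)=3c$, while $t_w(H')-\xi_w\ge r^{1/5}$. Take $a$ with $\|\chi(a)-\xi\|\le r_0$. Then $az$ lies over $\Omega_w(T)$ for $T=\lceil B_1\log r\rceil$. Each $a$ arises from at most two such traces. By Lemmas \ref{visits} and \ref{edgecount} and by \eqref{subpoly}, the number of these traces is at most
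$$1+O\bigl(N_w(\Omega_w(T),T)\bigr)\le\exp\bigl((\log r)^{o(1)}\bigr).$$
This proves (1). It also shows that $J$ contains a closed segment of length $r\exp(-(\log r)^{o(1)})$ lying in one trace. This gives (2), and Lemma \ref{overshoot} applied with $r/2$ gives (3).
\end{proof}

\section{Junctions and the classification}\label{junctions}

\subsection{A Diophantine lemma}
Let $g\ge1$. We say that $\gamma\in\mathfrak b\setminus\{0\}$ is \emph{$g$-located at} $\xi\in\Pi$ if $\log|\gamma|_i\le g-\xi_i$ for $i=1,2,3$.

\begin{lemma}\label{located}
There is $B_2$ with the following property. If $\gamma,\gamma'$ are $g$-located at $\xi,\xi'$ and $\|\xi-\xi'\|\ge B_2g$, then for every $w$,
$$\log|\gamma-\gamma'|_w\ge-\xi_w-B_2\,g\log\|\xi-\xi'\| .$$
\end{lemma}

\begin{proof}
By \eqref{product}, $\log|\gamma|_i=-\xi_i+O(g)$ for all $i$, and similarly for $\gamma'$. So $\gamma\ne\gamma'$ if $B_2$ is large. Choose $a,a'\in A$ with $\chi(a),\chi(a')$ within $r_0$ of $\xi,\xi'$. Then $a\gamma$ and $a'\gamma'$ lie in $\mathfrak b$ and have height $O(g)$. Apply Theorem \ref{baker} to $\gamma'/\gamma=\beta\cdot(a/a')$, where $\beta=a'\gamma'/(a\gamma)$.
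\end{proof}

\subsection{At most two long traces}

\begin{definition}
A \emph{junction} for $z$ at $\xi\in\Pi$, of \emph{width} $g$ and \emph{size} $\sigma$, is a triple of non-collinear points $P_1,P_2,P_3\in\cP$ such that the three lines joining them belong to $\cL$ and
$$D_{P_i}(\xi)\ge-g,\qquad t_i(P_i)\ge\xi_i+\sigma\qquad(i=1,2,3).$$
\end{definition}

\begin{lemma}\label{gap}
Let $s$ be large and $0<g\le s/(2M(s))$. Suppose that two traces of length at least $s$ on the $w$-edge of $H$ are at distance at most $g$. Let $\xi$ be a point between them. Then there is a junction at $\xi$ of width $g+c$ and size $s/M(s)-c$, with $P_w\notin H$.
\end{lemma}

\begin{proof}
We may assume that $w=1$. Let the traces belong to $H'$ and $H''$, in order of increasing second coordinate. By Proposition \ref{sparse}(3), coordinatewise,
\begin{align*}
t(H)&\ge\xi+(0,\ s,\ s),\\
t(H')&\ge\xi+(s/M(s),\ -g,\ s),\\
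t(H'')&\ge\xi+(s/M(s),\ s,\ -g).
\end{align*}
Both $D_{H'}$ and $D_{H''}$ are nonnegative at $\xi+(2g,-g,-g)$. So $H'$ and $H''$ are not parallel. Put $P_1=H'\cap H''$, $P_2=H\cap H''$ and $P_3=H\cap H'$. The points of the two traces are distinct, so the three lines are not concurrent. The required inequalities follow from \eqref{meet}.
\end{proof}

\begin{proposition}\label{two}
For all sufficiently large $r$ and all $z\in\tZ$, every segment $J$ of length $r$ in an edge is covered by at most two traces, up to a set of measure at most $r^{3/4}$.
\end{proposition}

\begin{proof}
Let $J$ lie in the $w$-edge of $H$, and put $M=M(r)$. Put $s_k=r^{2/3}M^{-3k}$, for those $k\ge0$ with $s_k\ge r^{1/2}$. Let $n_k$ be the number of traces meeting $J$ in length at least $s_k$. By Proposition \ref{sparse}(1) it suffices to prove $n_0\le2$, since the other traces and the exposed points have measure at most $(M+1)r^{2/3}$ in $J$.

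Suppose that $n_0\ge3$. The $n_k$ traces are separated by $n_k-1$ gaps. We claim that at most one of these gaps has length at most $g=s_k/M^2$.

Suppose that there are two, containing points $\xi$ and $\xi'$. Then $s_k\le\|\xi-\xi'\|\le r$. Lemma \ref{gap} gives junctions at $\xi$ and $\xi'$. Let $Q$ and $Q'$ be their points with index $w$, and put
$$\gamma=\lambda_H(Q)-\omega_H,\qquad\gamma'=\lambda_H(Q')-\omega_H .$$
These are nonzero elements of $\mathfrak b$. Since $\gamma=d_H(z)+\lambda_H(Q-z)$, it is $O(g)$-located at $\xi$. Likewise $\gamma'$ is $O(g)$-located at $\xi'$. Both $t_w(Q)$ and $t_w(Q')$ are at least $\xi_w+s_k/M-c$, so
$$\log|\gamma-\gamma'|_w\le-\xi_w-s_k/M+C .$$
Lemma \ref{located} gives $s_k/M\ll g\log r$, that is, $M\ll\log r$. This is false for large $r$, and the claim follows.

By Proposition \ref{sparse}(2), each of the other gaps contains a trace of length at least $g/M=s_{k+1}$. Therefore $n_{k+1}\ge2n_k-2$, and so $n_k\ge2^k+2$. We may take $k=\lfloor(\log r)^{3/4}/18\rfloor$. This contradicts $n_k\le M$ for large $r$.
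\end{proof}

\subsection{Large junctions are infinite}

\begin{proposition}\label{infinite}
There is $\sigma_0$ with the following property. If $z$ has a junction $P_1,P_2,P_3$ of size $\sigma\ge\sigma_0$ and width $g\le\sigma^{9/10}$, then $z=(P_1,P_2,P_3)$.
\end{proposition}

\begin{proof}
To shorten formulas, we measure points of $\Pi$ and the vectors $t(O)$ from the location of the junction. We may increase $\sigma$ to $\min_it_i(P_i)$, and we must show that this is infinite. Suppose instead that $\sigma=t_1(P_1)<\infty$. We write $x\approx y$ and $x\gtrsim y$ for equality and inequality up to $O(\sigma^{9/10})$.

For $i\ne j$, the three numbers $\min(t_k(P_i),t_k(P_j))$ are at least $-g$, and their sum is negative by \eqref{disjoint}. So each is at most $2g$. Taking $k=j$ gives $t_j(P_i)\approx0$. Thus
$$t(P_1)\approx(\sigma,0,0),\qquad t_1(P_2)\approx t_3(P_2)\approx0,\qquad t_2(P_2)\ge\sigma .$$
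Of the two sides through $P_1$, let $H$ be one with the smaller value of $t_1$. By symmetry we may assume that $H$ passes through $P_2$. By \eqref{meet},
$$|t_1(H)-\sigma|\le c,\qquad t_2(H)\gtrsim\sigma,\qquad t_3(H)\gtrsim0 .$$
So the $1$-edge of $H$ contains a segment $J$ on which $\xi_2$ runs from $\approx-\sigma$ to $\approx\sigma$.

Apply Proposition \ref{two} to $J$. On the half $\xi_2\le0$, apart from $O(\sigma^{9/10})$ at its ends, we have $D_{P_1}\ge-c$. By \eqref{disjoint} and \eqref{tracepoint}, a trace meeting this part has the point $P_1$, and there is only one such trace. It does not extend beyond $\xi_2=t_2(P_1)+c\approx0$. So a second trace covers the half $\xi_2\ge0$, up to $O(\sigma^{9/10})$. Its point $Q\in H$ differs from $P_1$, and \eqref{tracepoint} gives
$$t(Q)\gtrsim(\sigma,\sigma,-\sigma).$$

Let $y$ be one of the two coordinate functions of $K^2$ which is injective on $H$. Put $\gamma=y(P_2)-y(P_1)$ and $\gamma'=y(Q)-y(P_1)$. They are $O(\sigma^{9/10})$-located at $(0,0,0)$ and at $(\sigma,0,-\sigma)$ respectively. On the other hand $\gamma-\gamma'=y(P_2)-y(Q)$, and both $t_2(P_2)$ and $t_2(Q)$ are $\gtrsim\sigma$. Lemma \ref{located} with $w=2$ gives $\sigma\ll\sigma^{9/10}\log\sigma$. This is false if $\sigma_0$ is large.
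\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{lines}(3) we may assume that $L\neq\emptyset$. Fix a large constant $s$, and then a constant $R$ much larger than $s$. The set
$$\{z\in Z:\rho_z\le R\text{ on }\Pi\}$$
is closed, invariant and contains no rational line. By Lemma \ref{lines}(3) it is a finite set of torsion points. It remains to consider $z\in\tZ$, not over $L$, such that $D_{H_0}(\xi^0)>R$ for some $H_0\in\cL$ and $\xi^0\in\Pi$.

Let $H\in\cL$ satisfy $\sum_it_i(H)\ge3R$, as $H_0$ does. Since $z\notin H_F$, some $t_w(H)$ is finite. The $w$-edge of $H$ has length at least $3R$. By Proposition \ref{two} it carries a trace $I$ of length at least $s$, belonging to a line $H'$. There are two cases.

\emph{Case 1: the edge continues for a length $s$ beyond an endpoint of $I$.} Apply Proposition \ref{two} to the segment of length $2s$ centered at this endpoint. One of the two traces is $I$. The other has length at least $s/2$ and is at distance at most $2s^{3/4}$ from $I$. By Lemma \ref{gap} there is a junction of width $2s^{3/4}+c$ and size $s/(2M(s))-c$. Since $s$ is large, Proposition \ref{infinite} gives $z=(P_1,P_2,P_3)$. So $z$ defines a triangle point whose sides lie in $Z$.

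Move the junction to within $r_0$ of the origin by an element of $A$, and then move $z$ into $\cB$ by an element of $\Lambda$. The width is bounded, so the points $P_i$ now belong to a fixed finite subset of $\cP$. Thus only finitely many orbits arise in this way.

\emph{Case 2: otherwise.} Then $t_j(H')\ge t_j(H)-s$ for $j\neq w$. Moreover $I$ has length at least $3R-2s$, so Proposition \ref{sparse}(3) gives $t_w(H')\ge t_w(H)+3s$. In particular $\sum_it_i(H')\ge3R$, and we can repeat the argument with $H'$.

Suppose that Case 1 never occurs. We obtain a sequence $H_0,H_1,\dots,H_m$, where $m$ is the number of directions in $\cL$. All these lines have depth at least $R-ms>0$ at $\xi^0$. Two of them have the same direction, so by \eqref{disjoint} they coincide, say $H_k=H_l$ with $k<l$. An infinite coordinate of $t(H_i)$ remains infinite at the next step. So the set of infinite coordinates is constant for $k\le i\le l$. The sum of the finite coordinates then increases by at least $s$ at each of these steps. This contradicts $H_k=H_l$, and the proof is complete. \qed

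\section{Factors and the two-torus}\label{applications}

\begin{proof}[Proof of Theorem \ref{factors}]
The relation $Z=\{(x,x'):\pi(x)=\pi(x')\}$ is a proper closed invariant subset of $Y$. Its preimage $\tZ$ is an equivalence relation on $F$. A horizontal or vertical line in $\cL$ would make all points equivalent. So every line in $\cL$ is the graph of an invertible affine map of $K$, and these maps form a group. By Lemma \ref{lines}(1), their slopes form a finite subgroup of $K^\times$, so they are $\pm1$. The maps therefore induce a finite group $G$ of affine maps of $X$, normalized by $A$, and $L$ is the orbit relation of $G$.

The sides of a triangle have three distinct slopes. So no triangle point occurs in Theorem \ref{main}, and $Z\setminus L$ is a finite set of torsion points. Let $\Phi$ be its projection to the first factor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chain}]
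Along a descending chain of proper closed invariant sets, the finite set of rational lines stabilizes. By Theorem \ref{main} the complement of these lines consists of finitely many orbits, so it stabilizes too. The orbit of a triangle point is countably infinite, and hence null for every invariant probability measure. Applying Theorem \ref{main} to the support of the measure gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Let $X$ be the solenoid of $\times p,\times q$, and let $\varpi:Y\to\T^2$ be the quotient by the image of $(\Z_p\times\Z_q)^2$. Then $Y$ is the inverse limit of $\T^2$ under multiplication by $pq$. The set
$$Z=\{z\in Y:\varpi(az)\in W\text{ for all }a\in A\}$$
is closed, invariant and proper. Since $pW=qW=W$, we have $\varpi(Z)=W$. The map $\varpi$ sends rational lines onto rational circles. It sends a point all of whose components lie in $\Q^2$ to a rational point. So the first assertion follows from Theorem \ref{main} and the description of the accumulation points of a triangle orbit.

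An invariant measure on $\T^2$ lifts to an invariant measure on $Y$ whose support maps onto the original support. The second assertion therefore follows from Corollary \ref{chain}.
\end{proof}

\end{document}
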